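\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\cR{\mathcal R}
\def\cL{\mathcal L}
\def\O{\mathcal O}
\def\exc{\mathcal E}
\def\fm{\mathfrak m}
\def\fv{\mathfrak v}
\def\fM{\mathfrak M}
\def\<{\langle}
\def\>{\rangle}
\def\der{\partial}
\def\an{\mathrm{an}}
\def\anexp{\mathrm{an},\exp}
\def\imag{\mathrm i}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Solving O-minimal Differential Equations in Hardy Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

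\begin{abstract}
Let $\cR$ be an o-minimal expansion of the real field. We show that a Hardy field which is maximal among those closed under the definable functions of $\cR$ is a closed $H$-field. For a class of $\cR$ that includes all polynomially bounded structures, $\R_{\anexp}$, and the Pfaffian closure of $\R_{\an}$, these Hardy fields have the intermediate value property for definable differential equations of any order. They are then also elementarily equivalent in the language of $\cR$ with derivation and valuation. For $\R_{\anexp}$ their theory is that of the transseries.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
The normalization theorems of Aschenbrenner, van den Dries, and van der Hoeven \cite{N} lead in \cite{MH} to two results on Hardy fields. A differential polynomial that changes sign between two germs in a Hardy field has a zero between them in a Hardy field extension, and all maximal Hardy fields are elementarily equivalent to the differential field $\T$ of transseries. Here the equations are polynomial, and only polynomial expressions in a solution and its derivatives are shown not to oscillate. In this paper we replace polynomials, in both roles, by functions definable in an o-minimal structure.

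Let $\cR$ be an o-minimal expansion of the real field. An \emph{$\cR$-Hardy field} \cite{DMM} is a Hardy field $H$ such that $F(h_1,\dots,h_n)\in H$ whenever $h_1,\dots,h_n\in H$ and $F\colon\R^n\to\R$ is definable in $\cR$, with parameters. A curve whose coordinates lie in such a field eventually stays inside, or eventually stays outside, any given definable set. By Zorn, each $\cR$-Hardy field extends to a maximal one.

For an example, let $\cR$ be the structure from \cite{DS} in which the exponential function and Euler's $\Gamma$-function on $(0,+\infty)$ are definable. Let $h$ lie in an $\cR$-Hardy field $H\ni e^x$, and consider
\[ y'''+e^{y'}\arctan y''+y\,\Gamma(2+y^2)\ =\ h. \]
The difference of the two sides has opposite signs at $y=\pm(e^x+h^2)$. Theorem~B below then gives a solution in an $\cR$-Hardy field extension of $H$. Nothing is assumed about the growth of $h$, and $h$ need not have an asymptotic expansion.

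\subsection*{The main theorems}
An $H$-field is \emph{closed} if it is Liouville closed, $\omega$-free, and newtonian. The closed $H$-fields with small derivation are the models of the theory of the ordered valued differential field $\T$ \cite{ADH}. Our first result needs no hypothesis on $\cR$.

\begin{thmA}
Every maximal $\cR$-Hardy field is a closed $H$-field.
\end{thmA}

Call $\cR$ \emph{admissible} if it has a polynomially bounded reduct $\cR_0$, expanding the real field, with the following property. For each definable $f\colon\R^n\to\R$ there are finitely many definable open sets, with dense union, on each of which $f$ is a component of a definable $C^1$-map $g$ satisfying
\[ \partial g/\partial x_i\ =\ \Phi_i\big(x,g(x)\big)\quad(i=1,\dots,n),\qquad \Phi_i\text{ definable in }\cR_0. \]
Polynomially bounded structures are admissible. So are $\R_{\exp}$, $\R_{\anexp}$, the structure in the example, and the Pfaffian closure of any polynomially bounded structure with analytic cell decomposition (Section~\ref{sec:prelim}).

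\begin{thmB}
Suppose $\cR$ is admissible. Let $H$ be an $\cR$-Hardy field, $h\in H^k$, and let $F\colon\R^{k+n+1}\to\R$ be continuous and definable in $\cR$. If $f<g$ in $H$ and
\[ F(h,f,f',\dots,f^{(n)})\ <\ 0\ <\ F(h,g,g',\dots,g^{(n)}), \]
then every maximal $\cR$-Hardy field containing $H$ has an element $y$ with $f<y<g$ and $F(h,y,y',\dots,y^{(n)})=0$.
\end{thmB}

\begin{thmC}
Suppose $\cR$ is admissible. Then any two maximal $\cR$-Hardy fields are elementarily equivalent in the language of $\cR$ with derivation and valuation ring. This remains true with parameters from a common $\omega$-free $\cR$-Hardy subfield. For $\cR=\R_{\an}$ and $\cR=\R_{\anexp}$ they are elementarily equivalent in this language to $\T$.
\end{thmC}

For polynomially bounded $\cR$ we also show that maximal $\cR$-Hardy fields are maximal as Hardy fields (Corollary~\ref{cor:maxhardy}). We do not know whether Theorems~B and~C hold for every o-minimal $\cR$.

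\subsection*{Earlier work}
For the real field itself, Theorem~A is the main theorem of \cite{MH}. We use that theorem and do not reprove it. An intermediate value theorem for definable equations of order~$1$ is due to van den Dries \cite{Divp} for $\cR$-Hardy fields, and to Kaplan \cite{KL} in an abstract setting. Kaplan introduced the $H_T$-fields used below, studied their Liouville closures and immediate extensions \cite{KI,KL}, and raised the question of their model theory. Non-oscillation with respect to definable sets is known for certain analytic systems \cite{LSS,RSS}, and is studied for definable systems of two equations in \cite{LMS}.

\subsection*{Outline}
In \cite{N} the failure of newtonianity is traced to an element that is \emph{special}: it can be approximated to within every power of any error already achieved. In Section~\ref{sec:holes} we observe that the derivatives of such an element are approximated equally well, and that the resulting nested cubes determine a complete o-minimal type. A germ that stays in these cubes is therefore non-oscillating. Section~\ref{sec:hardy} constructs such a germ and proves Theorem~A. The fixed point argument there is of Lyapunov--Perron type, as in \cite{MH,vdH}.

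Section~\ref{sec:order} shows that for admissible $\cR$, special elements are the only new source of differential equations. Its tool is a linear approximation of definable functions by rational functions. Sections~\ref{sec:embed} and~\ref{sec:ivp} use the fact that the axiom ``positive infinite elements have positive derivative'' is a convex condition on the derivation. This yields an embedding theorem, modeled on \cite[16.2]{ADH}, as well as the intermediate value property. Section~\ref{sec:main} derives Theorems~B and~C.

\section{Preliminaries}\label{sec:prelim}

\noindent
We use the notation of \cite{ADH}, which is summarized in the introduction to \cite{N}. Thus $\O$, $\Gamma$, $C$ are the valuation ring, value group, and constant field of $K$, and $f^\dagger=f'/f$, $\psi(vf)=v(f^\dagger)$, $\Psi=\psi(\Gamma^{\neq})$. The field $K^\phi$ is $K$ with derivation $\phi^{-1}\der$; this derivation is small if $\phi$ is active. We write $|z|$ for the maximum norm of a tuple, and
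\[ j_ny\ :=\ (y,y',\dots,y^{(n-1)}). \]

\subsection*{$T$-differential fields}
The language $\cL$ has a symbol for each function definable in $\cR$, and $T$ is the $\cL$-theory of $\cR$. So substructures of models of $T$ are elementary. The words \emph{definable}, \emph{type}, \emph{independent}, and \emph{rank} refer to $\cL$ unless stated otherwise. A definable set is \emph{thin} if it has empty interior. Departing from \cite{ADH}, we let $K\<A\>$ be the $\cL$-structure generated by $A$ over $K$. If a definable $C^1$-function $\theta$ is convex or concave on $[s-r,s+r]$, then
\begin{equation}\label{eq:cauchy}
|\theta|\le W\text{ on }[s-r,s+r]\quad\Longrightarrow\quad|\theta'(s)|\le 2W/r.
\end{equation}

A \emph{$T$-differential field} is a model of $T$ with a derivation that obeys the chain rule for all $\emptyset$-definable $C^1$-functions with open domain. If $z$ is an independent $n$-tuple over such a field $K$ and $w\in K\<z\>^n$, then $K\<z\>$ is in a unique way a $T$-differential field extension of $K$ with $z'=w$ \cite[Lemma~2.13]{FK}. An element $y$ of an extension has \emph{finite order} over $K$ if $K\<y,y',\dots\>$ has finite rank over $K$; equivalently, some $j_ny$ is dependent over $K$. This notion is transitive in towers. If $u$ is an $n$-tuple with $u'\in K\<u\>^n$, then $K\<u\>$ is a differential subfield, and its elements have finite order over $K$.

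A \emph{pre-$H_T$-field} is a $T$-differential field that is a pre-$H$-field with respect to a \emph{$T$-convex} valuation ring, that is, a convex one closed under continuous $\emptyset$-definable functions. If it is an $H$-field, it is called an \emph{$H_T$-field}. Every $\cR$-Hardy field $H$ is an $H_T$-field, and an $\cL$-formula holds of $h\in H^k$ iff it holds in $\cR$ of $h(t)$ for all large $t$. Also $\T$ is an $H_T$-field for $\cR=\R_{\anexp}$. See the introduction to \cite{KL} for these facts.

\subsection*{Special elements}
An element $y\notin K$ of a valued field extension of $K$ is \emph{weakly immediate} over $K$ if $S:=v(y-K)$ has no largest element. Then $S$ is a downward closed subset of $\Gamma$. Such $y$ is \emph{special} if a nontrivial convex subgroup of $\Gamma$ is cofinal in $S$, and \emph{almost special} if $y/\fm$ is special for some $\fm\in K^\times$ \cite[1.5]{N}. We apply these words to $S$ as well. An almost special $S$ is invariant under some nonzero translation. If $\Gamma$ is divisible, $0\in S$, and $S$ is not special, then for each rational $q>1$ we have $q\gamma>S$ for all large enough $\gamma\in S$.

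\subsection*{Admissible structures}
When $\cR$ is admissible, we fix a witness $\cR_0$, taking $\cR_0=\cR$ if $\cR$ is polynomially bounded. We write $T_0$, $K\<A\>_0$, and \emph{$T_0$-order} for the corresponding notions.

If $\cR_0$ is polynomially bounded and defines $\exp|_{[0,1]}$, then $(\cR_0,\exp)$ is admissible. Indeed, its definable functions are piecewise compositions of $\exp$, $\log$, and $\cR_0$-definable functions \cite[Theorem~B]{DS}, and we let $g$ list the subterms.

Next let $\cR_0$ be polynomially bounded with analytic cell decomposition, and let $f$ be definable in its Pfaffian closure. By \cite[Corollary~1 and (P3)]{LS} and cell decomposition, there are finitely many open cells $U$ with dense union, each carrying a definable $C^1$-map $g(x)=(x,f(x),\dots)$ with $g(U)\subseteq N\cap W\subseteq Y$. Here $Y$ is a manifold of dimension $n$, $W$ is an integral manifold of an $\cR_0$-definable $C^1$-distribution $d$, and $N$ is an $\cR_0$-definable $C^2$-cell on which $d\cap TN$ has constant rank. Flow lines of vector fields in $d\cap TN$ that start in $W$ stay locally in $N\cap W$, so this rank is $n$. Hence $d\cap TN$ is the tangent bundle of $g(U)$, which provides the $\Phi_i$. So the Pfaffian closure is admissible.

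\begin{lemma}\label{lem:adm}
Suppose $\cR$ is admissible, and work in a $T$-differential field.
\begin{enumerate}
\item[(i)] An element of finite order over a $T$-differential subfield $K$ has finite $T_0$-order over $K$.
\item[(ii)] If $M_0$ is a $T_0$-differential subfield, then each element of the $\cL$-structure generated by $M_0$ has finite $T_0$-order over $M_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), write $y^{(n)}=f(u)$ where $u=(a,j_ny)$ is independent and $a$ is a tuple from $K$. Then $u$ lies in one of the open sets provided for $f$. For the corresponding $g$, the chain rule shows that $K\<j_ny,g(u)\>_0$ is closed under the derivation. For (ii), write the element as $f(u)$ with $u$ an independent tuple from $M_0$, and use $M_0\<g(u)\>_0$.
\end{proof}

Let $K\subseteq N$ be models of $T_0$ with compatible $T_0$-convex valuation rings. Their value groups are vector spaces over the field $\Lambda\subseteq\R$ of exponents of $\cR_0$. We need two facts.
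\begin{itemize}
\item[(V1)] $\dim_\Lambda\Gamma_N/\Gamma$ is at most the $T_0$-rank of $N$ over $K$ \cite[Section~5]{Dconv}.
\item[(V2)] If $z\in N$ is weakly immediate over $K$, then $K\<z\>_0$ is an immediate extension of $K$ (\cite{DS,Ty}; see also \cite[Section~1]{KI}).
\end{itemize}

\subsection*{Results on $H$-fields}
In the following list $K$ is a real closed pre-$H$-field with asymptotic integration.
\begin{itemize}
\item[(F1)] If $K$ is $\omega$-free, then so is each d-algebraic pre-$H$-field extension of $K$. If $K$ is closed, it has no proper immediate d-algebraic asymptotic extension \cite[13.6.1, 14.0.2]{ADH}.
\item[(F2)] If $K$ is an $\omega$-free $H$-field, then $K$ has an immediate $H$-field extension $\hat K$ such that $\hat K[\imag]$ is newtonian and $\hat K$ embeds over $K$ into every closed $H$-field extension of $K$ \cite[14.0.1, 14.5.4, 14.5.7]{ADH}.
\item[(F3)] An embedding of an $\omega$-free pre-$H$-subfield of a closed $H$-field into a closed $H$-field is a partial elementary map of ordered valued differential fields \cite[16.0.1, 16.3.19]{ADH}.
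\item[(F4)] Let $y$ be weakly immediate over $K$. Call $y$ \emph{of transcendental type} if for every $P\in K\{Y\}^{\neq}$ there are $a,\fm\in K$ and an active $\phi$ such that $y-a\prec\fm$ and $P^\phi_{+a,\times\fm}\sim P(a)$. If $y$ is not of transcendental type, then some $\hat y$ in an immediate d-algebraic extension of $K$ satisfies $v(\hat y-a)=v(y-a)$ for all $a\in K$ \cite[11.4.8]{ADH}.
\item[(F5)] Suppose $K$ is an $\omega$-free $H$-field, $K[\imag]$ is $1$-linearly newtonian, and $K$ is not newtonian. Then some element of an immediate $H$-field extension of $K$ is almost special and d-algebraic over $K$.
\item[(F6)] Every maximal Hardy field $E$ is a closed $H$-field, and every monic operator in $E[\imag][\der]$ is a product of monic operators of order~$1$ \cite{MH}.
\item[(F7)] A Liouville closed $H$-field with small derivation and the intermediate value property for differential polynomials is closed \cite{IVP}.
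\end{itemize}
For Liouville closed $K$ with archimedean $C$, (F5) is part of the Normalization Theorem of \cite{N}. In general, arrange small derivation. As in the proof of \cite[4.6.1]{N}, $K[\imag]$ has a minimal hole $(P,\fm,\hat a)$ of order $r\ge1$ and degree $>1$, where $\Re\hat a$, $\Im\hat a$ lie in an immediate $H$-field extension of $K$. Then $K[\imag]$ is $r$-linearly newtonian \cite[3.2.6]{N}, so $\hat a$ is almost special \cite[1.5.13]{N}. Hence so is $\Re\hat a$ or $\Im\hat a$ \cite[4.1.3]{N}.

\subsection*{Two estimates}
In an asymptotic field with small derivation, \cite[1.1.11]{N} applied to roots of $\fm$ gives
\begin{equation}\label{eq:der}
f\preceq\fm\prec1\quad\Longrightarrow\quad f^{(k)}\prec\fm^q\ \text{ for all $k$ and all rational $q<1$.}
\end{equation}
Moreover, if $\fv\prec1$ and $f\preceq\fv^{-k}$, then $f'\preceq\fv^{-k-1}$.

\begin{lemma}\label{lem:linear}
Let $L$ be a closed $H$-field with small derivation, $0<\fv\prec1$, $\fv^\dagger\le-1$, and let $A\in L[\der]$ be monic of order $n\ge1$. There is a finite set $\exc(A)\subseteq\Gamma_L$ such that for all $h\in L^\times$ with $vh\notin\exc(A)$:
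\begin{enumerate}
\item[(i)] $A(h)\succ\fv h$;
\item[(ii)] if $A\preceq\fv^{-1}$, and $B\in L[\der]$ has order $<n$ and $B\preceq\fv^n$, then $B(h)\prec A(h)$.
\end{enumerate}
Every element of $L^\times$ equals $A(h)$ for some such $h$.
\end{lemma}
\begin{proof}
Let $\exc(A)$ be the set of eventual exceptional values of $A$. It is finite, and the last claim holds, by \cite[1.4.5, 1.4.7]{N}. For $vh\notin\exc(A)$ we have $A(h)\asymp A^\phi h\succeq\phi^nh$ for some active $\phi$ \cite[1.4]{N}. Since $\phi\succ(\fv^{1/n})'\succeq\fv^{1/n}$, we get (i). If $h^\dagger\preceq\fv^{-1}$, then $h^{(k)}\preceq\fv^{-k}h$ for all $k$, so $B(h)\preceq\fv h$. Otherwise $h^{(k)}\sim h(h^\dagger)^k$ for all $k$ \cite[1.1.13]{N}, so $A(h)\sim h^{(n)}\succ B(h)$. This proves (ii).
\end{proof}

\section{$T$-Holes}\label{sec:holes}

\noindent
\emph{In this section $\cR$ is arbitrary and $K$ is a pre-$H_T$-field with asymptotic integration.}

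Let $y\prec1$ in a pre-$H$-field extension of $K$ be special over $K$, and let $\Delta$ be the convex subgroup cofinal in $v(y-K)$. Set
\[ \fM\ :=\ \{\fm\in K^>:\ 0<v\fm\in\Delta\}. \]
Let $\phi>0$ be active in $K$ with $\phi\le-\fv^\dagger$ for some $\fv\in\fM$, and form the tuples $j_ny$ using $\phi^{-1}\der$. A \emph{cube around $j_ny$} is a set $\{z\in K^n:|z-c|\le\fm\}$ with $\fm\in\fM$, $c\in K^n$, and $|c-j_ny|\prec\fm$. By \eqref{eq:der}, for each $\fm\in\fM$ we can take $c=j_na$ for any $a\in K$ close enough to $y$. Any two such cubes contain a third. A definable subset of $K^n$ is \emph{adherent} if it meets all of them.

\begin{definition}
The pair $(y,\phi)$ is a \emph{$T$-hole} in $K$ if for some $n$, some thin definable subset of $K^n$ is adherent.
\end{definition}

An almost special element that is d-algebraic over $K$, or has finite order over $K$ in a pre-$H_T$-field extension, gives a $T$-hole. To see this, make it special and $\prec1$ by an affine change over $K$, and take $\phi=-\fv^\dagger$. Then some $j_ny$ lies in a thin set defined over $K$. This set is adherent, because $K$ is an elementary substructure of the relevant real closed field or model of $T$.

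\begin{lemma}\label{lem:normal}
Let $(y,\phi)$ be a $T$-hole. After replacing $K$ by $K^\phi$ and translating $y$ by an element of $K$, there are $n\ge1$, $\fv\in\fM$ with $\fv^\dagger\le-1$, and a definable function $G\colon[-\fv,\fv]^n\to K$ such that:
\begin{enumerate}
\item[(i)] each definable subset of $K^n$ contains or avoids some cube around $j_ny$;
\item[(ii)] $G=G_0(h,\cdot\,)$, where $h$ is a tuple from $K$ and $G_0$ is $\emptyset$-definable and $C^2$ on an open set containing $\{h\}\times[-\fv,\fv]^n$;
\item[(iii)] the first and second partial derivatives of $G$ are bounded by $\fv^{-1}$;
\item[(iv)] $|j_{n+1}y|\prec\fv^{n+3}$, and for each $\fm\in\fM$ and all $a\in K$ close enough to $y$,
\[ F(a)\ :=\ a^{(n)}-G(j_na)\ \prec\ \fm. \]
\end{enumerate}
\end{lemma}
\begin{proof}
Let $n$ be least such that some thin $X\subseteq K^{n+1}$ is adherent. Finite subsets of $K$ are not adherent, so $n\ge1$. The boundary of a definable subset of $K^n$ is thin, hence avoids a cube. As cubes are definably connected, (i) follows.

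Some cell of $X$ is adherent, and so is its projection to $K^n$. That projection is therefore open, and the cell is the graph of a function $G$. Let $\fm\in\fM$ and take $b\in K$ with $|b-y^{(n)}|\le\fm$. The set $\{z:|G(z)-b|\le3\fm\}$ is adherent, so it contains a cube by (i). This gives the claim about $F$, and shows that $|G|\le1$ on some cube.

Write $G=G_0(h,\cdot\,)$ with $h$ independent. By (i) we can shrink this cube, say to radius $\fm$, so that $G_0$ is $C^3$ near $(h,z)$ for all $z$ in it, and all $\der_i^2G$ and $\der_i^2\der_kG$ have constant sign on it. Applying \eqref{eq:cauchy} twice bounds the first and second partial derivatives of $G$ by $32/\fm^2$ on the concentric cube of radius $\fm/4$. Now take $\fv\prec\fm^2$ small enough in $\fM$ and translate $y$.
\end{proof}

For a $T$-hole in this \emph{normal form} we set
\[ A\ :=\ \der^n-\sum_{i<n}\der_iG(0)\,\der^i\ \in\ K[\der],\qquad\text{so }A\preceq\fv^{-1}. \]
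If $f_1,f_2$ lie in a pre-$H_T$-field extension and $|j_nf_1|,|j_nf_2|\preceq\fv^{n+1}$, then the mean value theorem gives
\begin{equation}\label{eq:diff}
F(f_1)-F(f_2)\ =\ (A+B)(f_1-f_2),\qquad\operatorname{order}B<n,\quad B\preceq\fv^n.
\end{equation}

\subsection*{A first-order condition}
The absence of $T$-holes in a closed $H_T$-field turns out to be equivalent to an axiom scheme of Hensel type.

\begin{definition}
An $H_T$-field $L$ is \emph{$T$-closed} if it is a closed $H$-field and the following holds in $L^\phi$ for each active $\phi>0$ and each $n\ge1$:
\begin{itemize}
\item[(N)] if $0<\fv\prec1$, $\fv^\dagger\le-1$, and $G\colon[-\fv,\fv]^n\to L$ is a definable $C^2$-function with $|G(0)|\le\fv^{10}$ whose first and second partial derivatives are bounded by $\fv^{-1}$, then $f^{(n)}=G(j_nf)$ for some $f\preceq\fv^2$.
\end{itemize}
\end{definition}

\begin{prop}\label{prop:fill}
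Let a $T$-hole in $K$ be given in normal form, and let $L\supseteq K$ be $T$-closed. Then some $f\in L$ satisfies $F(f)=0$ and $v(f-a)=v(y-a)$ for all $a\in K$. The type of $j_nf$ over $K$ does not depend on $L$ or $f$.
\end{prop}
\begin{proof}
For $\fm\preceq\fv^{n+3}$ in $\fM$ take $a_\fm\in K$ with $|j_{n+1}(y-a_\fm)|\prec\fm$ and $F(a_\fm)\prec\fm^{10}$. Apply (N), with $\fm$ in place of $\fv$, to $u\mapsto G(j_na_\fm+u)-a_\fm^{(n)}$. This gives $f_\fm\in L$ with $F(f_\fm)=0$ and $|j_n(f_\fm-a_\fm)|\prec\fm$. By \eqref{eq:diff} and Lemma~\ref{lem:linear}, any nonzero difference of two $f_\fm$ has its valuation in the finite set $\exc(A)\subseteq\Gamma_L$. Choose $\fm_1$ so that every element of $\exc(A)$ above $v\fm_1$ lies above $\Delta$. Then $v(f_{\fm_1}-f_\fm)>\Delta$ for all $\fm\preceq\fm_1$, so $f:=f_{\fm_1}$ works. By \eqref{eq:der}, $j_nf$ lies in the extension to $L$ of every cube, so its type is fixed by Lemma~\ref{lem:normal}(i).
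\end{proof}

\begin{prop}\label{prop:newton}
A closed $H_T$-field is $T$-closed iff it has no $T$-holes.
\end{prop}
\begin{proof}
Proposition~\ref{prop:fill} with $L=K$ gives one direction. Suppose $K$ is closed without $T$-holes. Let $\fv$, $G$ be as in (N), and set $F(a):=a^{(n)}-G(j_na)$. We construct $a_0=0,a_1,\dots$ by transfinite recursion, for as long as $\varepsilon_\rho:=|F(a_\rho)|\neq0$, such that
\[ a_\sigma-a_\rho\prec\varepsilon_\rho^{9/10},\qquad\varepsilon_\sigma\prec\varepsilon_\rho^{3/2}\qquad(\rho<\sigma). \]
The process must stop, and it stops at a solution $\prec\fv^9$.

Given $a_\rho$, put $\varepsilon:=\varepsilon_\rho\preceq\fv^{10}$ and $A_\rho:=\der^n-\sum_i\der_iG(j_na_\rho)\der^i$. Lemma~\ref{lem:linear} gives $h$ with $A_\rho(h)=-F(a_\rho)$ and $h\prec\varepsilon/\fv\preceq\varepsilon^{9/10}$. Then $|j_nh|\prec\varepsilon^{4/5}$, so $F(a_\rho+h)\preceq\fv^{-1}|j_nh|^2\prec\varepsilon^{3/2}$ by Taylor's formula. Set $a_{\rho+1}:=a_\rho+h$.

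Let $\sigma$ be a limit ordinal. Take $y$ in an elementary extension of $K$ with $y-a_\rho\prec\varepsilon_\rho^{9/10}$ for all $\rho<\sigma$. Suppose no element of $K$ has this property. Then $y$ is special, since the $v\varepsilon_\rho$ are cofinal in a convex subgroup. This subgroup contains $v\fv$, and the points $(j_na_\rho,G(j_na_\rho))$ show that the graph of $G$ is adherent. So we have a $T$-hole, a contradiction. Hence we can take $a_\sigma\in K$ with this property. Then $F(a_\sigma)-F(a_\rho)\prec\varepsilon_\rho^{7/10}$ for all $\rho<\sigma$, and replacing $\rho$ by $\rho+2$ gives $\varepsilon_\sigma\prec\varepsilon_\rho^{3/2}$.
\end{proof}

\section{Filling $T$-Holes in Hardy Fields}\label{sec:hardy}

\noindent
\emph{In this section $\cR$ is arbitrary, $H$ is a maximal $\cR$-Hardy field, and $E$ is a maximal Hardy field containing $H$.}

A definable $X\subseteq H^n$ has fibers $X_t\subseteq\R^n$, obtained by evaluating its parameters at large $t$. A tuple $u$ of germs is \emph{non-oscillating} if for each such $X$, either $u(t)\in X_t$ for all large $t$, or $u(t)\notin X_t$ for all large $t$.

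\begin{lemma}\label{lem:germs}
Let $(u_i)$ be a family of $C^1$-germs whose finite subtuples are non-oscillating. Suppose each $u_i'$ is a definable function over $H$ of such a subtuple. Then all $u_i$ lie in $H$.
\end{lemma}
\begin{proof}
Consider the germs $g(h,u)$, where $g$ is $\emptyset$-definable, $h$ is a tuple from $H$, and $u$ is a finite subtuple. They form a field closed under the definable functions of $\cR$. The curve $(h,u)$ eventually stays in a $C^1$-cell on which $g$ is $C^1$, and $g$ extends from this cell to a definable $C^1$-function on an open set. By the chain rule the field is closed under differentiation. So it is an $\cR$-Hardy field, and thus equals $H$.
\end{proof}

\subsection*{Equations of order at most $2$}
The next lemma is an instance of the Rolle argument familiar from Khovanskii's theory.

\begin{lemma}\label{lem:rolle}
If $f\in E$ and $H(f,f',\dots)$ has transcendence degree $\le2$ over $H$, then $f\in H$.
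\end{lemma}
\begin{proof}
Suppose $f\notin H$. Then $f$ realizes a cut in $H$, so it is non-oscillating by o-minimality. If the transcendence degree is $1$, then $f'$ is a semialgebraic function of $f$ over $H$, and Lemma~\ref{lem:germs} applies. Otherwise $f''(t)=G(t,f(t),f'(t))$, where $G$ is semialgebraic over $H$ and is $C^1$ near the curve $(t,f,f')$ for large $t$. It suffices to show that $(f,f')$ is non-oscillating. By cell decomposition, it is enough that $u:=f'-\theta(t,f)$ has eventually constant sign for every function $\theta$ definable over $H$.

Such $\theta(t,s)$ is $C^1$ near the curve $(t,f)$ for large $t$. The germ
\[ \nu\ :=\ G(t,f,\theta)-\theta_t-\theta_s\theta,\qquad\text{with $\theta,\theta_t,\theta_s$ evaluated at $(t,f)$,} \]
is a definable function of $f$ over $H$, once $G$ is extended by zero. So $\nu$ has eventually constant sign. Near each large zero of $u$ we have $u'=\nu+O(|u|)$. If $\nu\ne0$, then $u$ crosses all its large zeros in the same direction, so it has at most one. If $\nu=0$, then the zero set of $u$ is open and closed in a half-line.
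\end{proof}

\begin{cor}\label{cor:start}
$H$ is Liouville closed and $\omega$-free, and $H[\imag]$ is $1$-linearly newtonian.
\end{cor}
\begin{proof}
By (F6), $E$ is closed. So $H$ is Liouville closed by Lemma~\ref{lem:rolle}. As $E$ is Schwarz closed \cite[14.2.20]{ADH}, each $b\in H$ equals $\omega(-g^{\dagger\dagger})$ or $\sigma(g^\dagger)$ for some $g\succ1$ in $E$. These are equations of order $\le2$ for $g^{\dagger\dagger}$ and $g^\dagger$, so repeated use of the lemma gives $g\in H$. Thus $H$ is Schwarz closed, and hence $\omega$-free \cite[11.8.30, 11.8.33]{ADH}.

By the lemma, $H[\imag]$ contains every solution in $E[\imag]$ of a linear equation of order~$1$ over $H[\imag]$. Since $E[\imag]$ is newtonian, it follows that $H[\imag]$ is $1$-linearly surjective and $\operatorname{I}(H[\imag])\subseteq H[\imag]^\dagger$. Now apply \cite[1.7.28]{N}.
\end{proof}

\subsection*{Equations of higher order}
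We factor the linear part over $E[\imag]$. The factors are used only for estimates, so they need not lie in an $\cR$-Hardy field.

\begin{prop}\label{prop:noholes}
$H$ has no $T$-holes.
\end{prop}
\begin{proof}
Suppose $(y,\phi)$ is a $T$-hole. Take $\ell\in H$ with $\ell'=\phi$; then $\ell>\R$. Composition with the inverse of $\ell$ maps $H^\phi$ isomorphically onto a maximal $\cR$-Hardy field. So we may assume $\phi=1$ and that the hole is in normal form. Let $\fm$ range over $\fM$. Write
\[ F(f)=A(f)-R(j_nf),\qquad R(z):=G(z)-\nabla G(0)\cdot z. \]
For large $t$, $R$ is continuous in $(t,z)$, and has Lipschitz constant $\le\fv^n/2$ in $z$ on the set $|z|\le\fv^{n+2}$.

By (F6), $A=(\der-g_n)\cdots(\der-g_1)$ with $g_k\in E[\imag]$, and $g_k\preceq\fv^{-1}$ by \cite[3.1.6]{N}. For a complex $C^n$-germ $u$ set
\[ w_1:=u,\qquad w_{k+1}:=w_k'-g_kw_k,\qquad w:=(w_1,\dots,w_n), \]
so $w_{n+1}=A(u)$. The coefficient of $u^{(l)}$ in $w_{k+1}$ is $\preceq\fv^{l-k}$. Hence the unitriangular matrix relating $w$ to $j_nu$, and its inverse, have entries $\preceq\fv^{1-n}$. For large $t$, independent of $u$, we get
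\begin{equation}\label{eq:w}
|w|\le\fv^{-n}|j_nu|,\qquad|j_nu|\le\fv^{-n}|w|.
\end{equation}

Call $k$ \emph{stable} if $\Re g_k<\fm^\dagger$ for all $\fm$. Since $\fv^\dagger\le-1$ and $\fv^4\fM\subseteq\fM$, there is $\fm_*\preceq\fv^{2n+3}$ in $\fM$ such that for all $\fm\preceq\fm_*$,
\[ \Re g_k\le\fm^\dagger-4\ \text{ if $k$ is stable},\qquad\Re g_k\ge\fm^\dagger+4\ \text{ otherwise}. \]
Given such $\fm$, we work on a half-line $[t_0,\infty)$ with $t_0$ large enough. Set $e_k:=\exp\int_{t_0}g_k$ and
\[ (I_kb)(t)\ :=\ e_k(t)\int_{s_k}^tb/e_k,\qquad s_k:=t_0\text{ if $k$ is stable},\quad s_k:=\infty\text{ otherwise}. \]
Then $(\der-g_k)I_kb=b$. From $(\fm/|e_k|)'=(\fm^\dagger-\Re g_k)\,\fm/|e_k|$ we obtain
\begin{equation}\label{eq:I}
|b|\le\fm\quad\Longrightarrow\quad|I_kb|\le\fm/4.
\end{equation}
Also $|e_k|/\fm$ tends to $0$ if $k$ is stable, and to $\infty$ otherwise.

\medskip\noindent
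\textbf{Claim 1:} \emph{For each $\fm\preceq\fm_*$ there are $a_\fm\in H$ and a real $C^n$-germ $f_\fm$ such that $|j_{n+1}(y-a_\fm)|\prec\fm$, $F(f_\fm)=0$, and $|j_n(f_\fm-a_\fm)|\le\fv^{-n}\fm$.}

\smallskip\noindent
Take $a=a_\fm$ with $|j_{n+1}(y-a)|\prec\fm$ and $F(a)\prec\fm$. For continuous real $b$ with $|b|\le\fm$ put $Ib:=\Re(I_1\cdots I_nb)$. As $A$ is real, $A(Ib)=b$. By \eqref{eq:w} and \eqref{eq:I}, $|j_nIb|\le\fv^{-n}\fm$. Hence
\[ b\ \mapsto\ R(j_na+j_nIb)-R(j_na)-F(a) \]
maps the set of these $b$ into itself, and is a contraction with constant $1/2$ for the norm $\sup|b|/\fm$. For its fixed point $b$, the germ $f_\fm:=a+Ib$ is as claimed.

\medskip\noindent
\textbf{Claim 2:} \emph{Let $u$ be the difference of two germs from Claim~1. If the corresponding $w$ is $O(\fm_*)$, then it is $O(\fm)$ for every $\fm\preceq\fm_*$.}

\smallskip\noindent
The Lipschitz bound for $R$ and \eqref{eq:w} give $|w_{n+1}|\le|w|$. Choose $t_0$ to work for both $\fm$ and $\fm_*$. Each $w_k-I_kw_{k+1}$ is a constant multiple of $e_k$. If $k$ is not stable, this multiple is $0$, because it is $O(\fm_*)$. If $k$ is stable, it is bounded by $c\,\fm$ for some real $c$. So by \eqref{eq:I}, for real $\alpha,\beta\ge0$,
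\[ |w|\le\alpha\fm+\beta\fm_*\quad\Longrightarrow\quad|w|\le(c+\alpha/4)\,\fm+(\beta/4)\,\fm_* \]
on $[t_0,\infty)$. Iterating gives $|w|\le2c\,\fm$, which proves the claim.

\medskip
Now put $\fm_1:=\fv^{2n}\fm_*$ and $f:=f_{\fm_1}$. For $\fm\preceq\fm_1$ we have $j_n(f-f_\fm)=O(\fv^{-n}\fm_1)$. So Claim~2 applies, and $j_n(f-a_\fm)=O(\fv^{-n}\fm)$. Thus $j_nf$ eventually lies in each cube around $j_ny$. By Lemma~\ref{lem:normal}(i) it is non-oscillating, so $f\in H$ by Lemma~\ref{lem:germs}. But then $v(y-f)>\Delta$, which is absurd.
\end{proof}

The following contains Theorem~A.

\begin{theorem}\label{thm:hardy}
Every maximal $\cR$-Hardy field is $T$-closed.
\end{theorem}
\begin{proof}
If $H$ were not newtonian, then Corollary~\ref{cor:start} and (F5) would give a $T$-hole, contrary to Proposition~\ref{prop:noholes}. So $H$ is closed, and Proposition~\ref{prop:newton} applies.
\end{proof}

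\section{Elements of Finite Order}\label{sec:order}

\noindent
\emph{From now on $\cR$ is admissible.}

\subsection*{Linear approximation}
Let $K\subseteq A\subseteq B$ be valued fields. We say that \emph{$A$ approximates $B$ over $K$} if for each finite-dimensional $K$-subspace $V$ of $B$ there is an $A$-linear map $\tau\colon B\to A$ with $\tau f\sim f$ for all nonzero $f\in V$. By adding $1$ to $V$ and dividing by $\tau(1)$, we can arrange $\tau(1)=1$. The relation is transitive, and persists when $K$ is replaced by a subfield.

\begin{lemma}\label{lem:onevar}
Let $K\subseteq K\<z\>_0$ be models of $T_0$ with compatible $T_0$-convex valuation rings. If $z$ is weakly immediate but not almost special over $K$, then $K(z)$ approximates $K\<z\>_0$ over $K$.
\end{lemma}
\begin{proof}
Put $S:=v(z-K)$. View the elements of $K\<z\>_0$ as germs at $z$ of $T_0$-definable functions over $K$. Then $D:=d/dz$ is a derivation with constant field $K$. By (V2), each $f\neq0$ satisfies $f\sim b$ for some $b\in K$. On some interval around $z$ with endpoints in $K$, the function $f$ is convex or concave, and $|f|\le2|b|$. So by \eqref{eq:cauchy},
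\begin{equation}\label{eq:D}
\fm\,Df\preceq f\quad\text{for all $\fm\in K^\times$ with $v\fm$ large enough in $S$.}
\end{equation}

Let $V$ have basis $f_1,\dots,f_d$. Define $B_0:=1$ and $B_k:=(D-g_k)B_{k-1}$, where $g_k$ is the logarithmic $D$-derivative of $B_{k-1}f_k\neq0$. Then $B_d=D^d+\sum_{i<d}c_iD^i$ annihilates $V$. Here $c_i$ is an integer polynomial in the $D^lg_k$ that is isobaric of weight $d-i$, if $D^lg_k$ is given weight $l+1$. By \eqref{eq:D} there is $\fm$ with $v\fm\in S$ and $\fm^{d-i}c_i\prec1$ for all $i$. Replace $z$ by $z/\fm$. Then $0\in S$, and on some interval $J$ around $z$,
\[ |D^df|\le\max_{i<d}|D^if|\quad\text{for all }f\in V. \]
As $S$ is not special, there is $a\in J\cap K$ such that $\varepsilon:=|z-a|\prec1$ and $d\,v\varepsilon>(d-1)S$.

For $f\in V$ let $\pi f$ be the Taylor polynomial of degree $<d$ of $f$ at $a$, and $\|f\|:=\max_{i<d}|D^if(a)|$. If $W$ is the maximum of $\max_{i<d}|D^if|$ between $a$ and $z$, then $W\le\|f\|+\varepsilon W$ by the mean value theorem. Hence
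\[ f-\pi f\ \preceq\ \|f\|\varepsilon^d. \]
In particular $\pi$ is injective, so it maps $V$ onto the polynomials of degree $<d$. For $\alpha\in K[\imag]$ we have $v(z-\alpha)\le v(z-\Re\alpha)\in S$. Factoring $\pi f$ over $K[\imag]$ and using Gauss's lemma gives $v(\pi f)\le v\|f\|+(d-1)\gamma$ for some $\gamma\in S$. Thus $f\succ\|f\|\varepsilon^d$ for nonzero $f\in V$.

Take $e_i\in V$ with $\pi e_i=(z-a)^i$ for $i<d$, and consider the module they generate over the valuation ring of $K(z)$. A minimal generating subset of the $e_i$ is linearly independent over $K(z)$: divide a relation by its dominant coefficient. Take a $K(z)$-linear $\tau\colon K\<z\>_0\to K(z)$ that agrees with $\pi$ on this subset. Then $\tau e-e\preceq\varepsilon^d$ on the whole module. Hence $\tau f-f\preceq\|f\|\varepsilon^d\prec f$ for nonzero $f\in V$.
\end{proof}

\begin{lemma}\label{lem:basechange}
Suppose $A$ approximates $B$ over $K$, and $z$ is transcendental over $B$. Let $U\subseteq A$ be a finite-dimensional $K$-subspace such that for each $P\in B[Z]^{\neq}$ we have $P(\ell)\sim P(z)$ for all $\ell\in U$ close enough to $z$. Then $A(z)$ approximates $B(z)$ over $K$.
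\end{lemma}
\begin{proof}
Let $V\subseteq B(z)$ be finite-dimensional over $K$, with $1\in V$. Take $Q\in B[z]^{\neq}$ with $QV\subseteq B[z]$. The values $P(\ell)$ with $P\in QV$ and $\ell\in U$ span a finite-dimensional $K$-subspace of $B$. Take $\tau\colon B\to A$ for this subspace, and let $P^\tau$ be the result of applying $\tau$ to the coefficients of $P$. For nonzero $P\in QV$ and $\ell\in U$ close enough to $z$ we have $P^\tau(\ell)=\tau(P(\ell))\sim P(\ell)$, and hence $P^\tau(z)\sim P(z)$. Extend the $A[z]$-linear map $P\mapsto P^\tau$ to an $A(z)$-linear map $\tau_1\colon B(z)\to A(z)$. Then $f\mapsto\tau_1(Qf)/\tau_1(Q)$ is as required.
\end{proof}

\begin{prop}\label{prop:trans}
Let $K$ be a pre-$H_{T_0}$-field with asymptotic integration. Let $y$ in a pre-$H_{T_0}$-field extension be weakly immediate over $K$, of transcendental type, and not almost special. Then $y$ has infinite $T_0$-order, and $K\<y,y',\dots\>_0$ is an immediate extension of $K$. Moreover, the $T_0$-type of each $j_ny$ over $K$ is implied by its semialgebraic type.
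\end{prop}
\begin{proof}
Put $S:=v(y-K)$ and
\[ U_n:=K+Ky+\dots+Ky^{(n-1)},\qquad A_n:=K(j_ny),\qquad K_n:=K\<j_ny\>_0. \]
Let $S_n$ be the downward closed set of all $v\fm+n\,v\phi$ with $v\fm\in S$ and $\phi$ active. It has no largest element. It is also not almost special. For otherwise $S_n+\delta=S_n$ for some $\delta>0$. From $\Psi<\psi(\delta)+\delta$ we then get $S_n=S+n\psi(\delta)$, so $S$ would be almost special.

We claim that $v(y^{(n)}-A_n)\subseteq S_n$ and that $v(y^{(n)}-U_n)$ is cofinal in $S_n$. If $y-a\prec\fm$ and $\phi$ is active, then for some $\ell\in U_n$,
\[ (y^{(n)}-\ell)/(\fm\phi^n)\ =\ (\phi^{-1}\der)^n\big((y-a)/\fm\big)\ \prec\ 1. \]
This gives the cofinality. Next let $P,Q\in K\{Y\}$ involve only $Y^{(i)}$ with $i<n$, where $Q\ne0$, and put $R:=QY^{(n)}-P$. Take $a,\fm,\phi$ as in (F4) for the product $QR$; they work for both factors. Then $Q(y)\sim Q(a)$ and $R(y)\sim R(a)$. Moreover $R(a)$ strictly dominates the coefficient $Q(a)\fm\phi^n$ of $Y^{(n)}$ in $R^\phi_{+a,\times\fm}$. So $v\big(R(y)/Q(y)\big)\in S_n$, which proves the claim.

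We now show by induction that $K_n$ is immediate over $K$ and that $A_n$ approximates $K_n$ over $K$. This is trivial for $n=0$. Assume it for $n$ and put $z:=y^{(n)}$. Suppose $g\in K_n$ and $v(z-g)\notin S_n$. Then $g-\ell\asymp z-\ell$ for all $\ell\in U_n$. Take $\tau$ for $U_n+Kg$ with $\tau(1)=1$. For all $\ell\in U_n$,
\[ \tau g-g\ =\ \tau(g-\ell)-(g-\ell)\ \prec\ z-\ell. \]
So $v(z-\tau g)>S_n$, contradicting the claim. Thus $v(z-K_n)=S_n$. In particular $z\notin K_n$, and $K_{n+1}$ is immediate by (V2). The cut of $z$ over $K_n$ is determined by inequalities $|z-\ell|<\fm$ with $\ell\in U_n$ and $\fm\in K$, which gives the statement on types.

Factoring over $K_n[\imag]$ shows that Lemma~\ref{lem:basechange} applies with $U=U_n$. So $A_{n+1}$ approximates $K_n(z)$ over $K$. By Lemma~\ref{lem:onevar}, $K_n(z)$ approximates $K_{n+1}$ over $K_n$. This completes the induction.
\end{proof}

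\subsection*{Consequences for extensions}
We use the pc-sequences $(\lambda_\rho)$ and $(\omega_\rho)$ of \cite[11.5, 11.7]{ADH}. Let $K$ be $\omega$-free. For pseudolimits $\lambda$ and $\omega$ of these sequences, $v(\lambda-K)$ and $v(\omega-K)$ are the downward closures of $\Psi$ and $2\Psi$. These sets are invariant under no nonzero translation, so $\lambda$ and $\omega$ are not almost special. If $g$ in a pre-$H$-field extension satisfies $\Gamma^<<vg<0$, then $-g^{\dagger\dagger}$ is a pseudolimit of $(\lambda_\rho)$, and $\omega(-g^{\dagger\dagger})$ is one of $(\omega_\rho)$.

\begin{cor}\label{cor:omega}
Let $K$ be an $\omega$-free pre-$H_{T_0}$-field, and $N$ a pre-$H_{T_0}$-field extension whose elements have finite $T_0$-order over $K$. Then $N$ is $\omega$-free and $\Gamma^<$ is cofinal in $\Gamma_N^<$. The same holds with $T$ in place of $T_0$.
\end{cor}
\begin{proof}
By (F1) and (F4), a pseudolimit of $(\omega_\rho)$ is of transcendental type. So $N$ contains none, by Proposition~\ref{prop:trans}. This gives the cofinality by the preceding remark, and then the $\omega$-freeness of $N$. For $T$, use Lemma~\ref{lem:adm}(i).
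\end{proof}

The next argument is a variant of \cite[16.1]{ADH}.

\begin{lemma}\label{lem:nested}
Let $K$ be a closed $H$-field and $N\neq K$ an $H$-field extension with the same constants and no weakly immediate element. Then there are $f_k\in N^\times$ and $g_k\in K^\times$ with $f_{k+1}=(f_k/g_k)^\dagger$, such that the $v(f_k/g_k)$ lie in distinct archimedean classes that contain no element of $\Gamma$.
\end{lemma}
\begin{proof}
As $K$ and $N$ have the same residue field, for each $f\in N\setminus K$ the maximum of $v(f-K)$ lies outside $\Gamma$. Take $f_0$ with $vf_0\notin\Gamma$. Given $f_k$ with $\beta_k:=vf_k\notin\Gamma$, we have $f_k^\dagger\notin K=K^\dagger$, since otherwise $f_k\in CK$. So we can choose $g_k$ such that
\[ \beta_{k+1}\ =\ v\big((f_k/g_k)^\dagger\big)\ =\ \max_{\gamma\in\Gamma}\psi(\beta_k-\gamma)\ \notin\ \Gamma. \]
Now $N$ has no pseudolimit of $(\lambda_\rho)$, so $\Psi$ is cofinal in $\Psi_N$. For $k\ge1$ we have $\beta_k\in\Psi_N$; take $\gamma\in\Psi$ above $\beta_k$. Then $\beta_{k+1}\ge\psi(\beta_k-\gamma)>\beta_k$ by \cite[6.5.4]{ADH}. So the $v(f_k/g_k)$ have distinct $\psi$-values outside $\Gamma$. As $\psi$ is constant on archimedean classes, we are done.
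\end{proof}

\begin{theorem}\label{thm:max}
Let $K$ be $T$-closed and $N$ an $H_T$-field extension with the same constants. Then every $y\in N\setminus K$ has infinite order over $K$.
\end{theorem}
\begin{proof}
Otherwise $N_0:=K\<y,y',\dots\>_0$ has finite $T_0$-rank over $K$, by Lemma~\ref{lem:adm}. An almost special element of $N_0$ would give a $T$-hole in $K$. Any other weakly immediate element would be of transcendental type, by (F1) and (F4), contradicting Proposition~\ref{prop:trans}. So Lemma~\ref{lem:nested} applies to $N_0$, and $\Gamma_{N_0}/\Gamma$ has infinite dimension over $\Lambda$. This contradicts (V1).
\end{proof}

\section{An Embedding Theorem}\label{sec:embed}

\subsection*{Convexity}
For a pre-$H_T$-field $K$, let $K^{>\O}$ be the set of its elements $>\O$. The following lemma does not use admissibility.

\begin{lemma}\label{lem:convex}
Let $K$ be a pre-$H_T$-field with asymptotic integration, $n\ge1$, and $M=K\<z_0,\dots,z_{n-1}\>$ with $z$ independent over $K$. For $i=1,2$ let $\iota_i$ be an $\cL$-embedding over $K$ of $M$ into a pre-$H_T$-field extension of $K$, with $\iota_iz=j_ny_i$. Let $G\in M$ satisfy
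\[ y_1^{(n)}\le\iota_1G,\qquad\iota_2G\le y_2^{(n)}. \]
Give $M$ the derivation with $z'=(z_1,\dots,z_{n-1},G)$ and the valuation ring $\O_M:=\{f:|f|<K^{>\O}\}$. Then $M$ is a pre-$H_T$-field extension of $K$.
\end{lemma}
\begin{proof}
For each continuous $\emptyset$-definable $\theta$ there is an increasing $\emptyset$-definable homeomorphism $\chi$ with $|\theta(s)|\le\chi(|s|)$. Since $\chi^{-1}$ preserves $K^{>\O}$, the ring $\O_M$ is $T$-convex. For $f\in M$ the chain rule gives
\[ (\iota_if)'\ =\ \iota_i(f')+\iota_i(\partial f/\partial z_{n-1})\cdot\big(y_i^{(n)}-\iota_iG\big). \]
The last term is $\le0$ for at least one $i$. If $f>\O_M$, then the left side is positive for both $i$, so $f'>0$.

It remains to show that $f'\prec g^\dagger$ for $f\preceq1\prec g$ in $M$. Take $b\in K^{>\O}$ with $b\prec g$, and then $c\in K^{>\O}$ with $c'\prec b^\dagger$, using asymptotic integration. By what we just showed, $|g/b|'>0$ and $(c\pm f)'>0$. Hence $|f'|<c'\prec b^\dagger<g^\dagger$.
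\end{proof}

We apply this when $j_ny_1$ and $j_ny_2$ are independent of the same type, but $j_{n+1}y_1$ and $j_{n+1}y_2$ have different types. By o-minimality, a suitable $G$ then exists, possibly after interchanging $y_1$ and $y_2$.

\subsection*{Two special kinds of extensions}

\begin{lemma}\label{lem:planar}
Let $K$ be a Liouville closed $H_T$-field without $T$-holes, and $\hat K$ an immediate $H$-field extension. Let $z\in\hat K[\imag]\setminus K[\imag]$ satisfy $z'=gz+f$ with $f,g\in K[\imag]$. Then the semialgebraic type of $(\Re z,\Im z)$ over $K$ implies a complete type.
\end{lemma}
\begin{proof}
Put $S:=v(z-K[\imag])$ and let $\fm$ range over the positive elements of $K$ with $v\fm\in S$. One of $v(\Re z-K)$ and $v(\Im z-K)$ equals $S$ \cite[4.1.3]{N}. As there are no $T$-holes, $S$ is not almost special. As in Lemma~\ref{lem:normal}(i), it suffices to show that no thin definable $X\subseteq K[\imag]$ meets all discs $D_\fm:=\{\zeta:|\zeta-z|\le\fm\}$.

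Suppose $X$ does. No single point lies in all $D_\fm$. Decomposing $X$, and multiplying $z$ by $\imag$ if necessary, we arrange $X=\{s+\theta(s)\imag:s\in J\}$. Here $J$ is an open interval, $\theta$ is $C^3$, $|\theta'|\le1$, and $\theta'$ is convex or concave.

We have $v(\Re z-b)\in S$ for all $b\in K$. Otherwise, as $\theta$ is Lipschitz, the point of the closure of $X$ with abscissa nearest to $b$ would lie in all $D_\fm$. Applying this to the endpoints of $J$ gives $\fm_0$ such that all points within $2\fm_0$ of $\Re z$ lie in $J$. By \eqref{eq:cauchy}, $|\theta''|\le2/\fm_0$ within $\fm_0$ of $\Re z$. Choose $\fm\prec\fm_0$ with $v(\fm^2/\fm_0)>S$. Then $X\cap D_\fm$ lies within distance $\preceq\fm^2/\fm_0$ of a tangent line of $X$. So the distance from $z$ to this line has valuation $>S$.

Apply a rigid motion over $K$ that takes this line to the real axis, and then divide $z$ by some $e\in K^>$ with $e^\dagger=\Re g$. Renaming, we have $z=\xi+\eta\imag$ with
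\[ v\eta>S=v(\xi-K),\qquad\xi'=-\beta\eta+f_1,\qquad\eta'=\beta\xi+f_2\qquad(\beta,f_1,f_2\in K). \]
Subtracting from $\xi$ a suitable primitive of $f_1$, we arrange $f_1=0$ and $\xi\not\asymp1$. Let $\fm\not\asymp1$ with $\fm\prec\xi$. Then $\beta\eta=-\xi'\succ\fm'$, so $\beta\neq0$ and $\beta\fm\succ\fm'$. Also $\eta'\prec\fm'$, so $\xi+f_2/\beta=\eta'/\beta\prec\fm$. As $v\fm$ can be arbitrarily large in $S$, this contradicts $v(\xi-K)=S$.
\end{proof}

\begin{lemma}\label{lem:logs}
Let $L$, $L^*$ be $T$-closed. Let $M_0$ be a $T_0$-differential subfield of $L$, let $M$ be the $\cL$-structure it generates, and let $i\colon M\to L^*$ be an embedding of $T$-differential fields. Suppose that for some $y\in M_0$ the roots $y^{1/k}$ are coinitial in $M_0^{>\O}$ and their images are coinitial in $(iM_0)^{>\O}$. Then $i$ extends to an embedding into $L^*$ of an $\omega$-free pre-$H_T$-subfield of $L$.
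\end{lemma}
\begin{proof}
Put $y_0:=y$ and choose $y_{k+1}\in L$ with $y_{k+1}'=y_k^\dagger$. If $\cR$ defines $\log$, take $y_{k+1}=\log y_k$. Then $y_{k+1}$ is positive infinite and smaller than all roots of $y_k$. By (V1) and induction, the roots of $y_k$ are coinitial among the positive infinite elements of the differential field $M_k:=M_0\<y_1,\dots,y_k\>_0$. So each $M_k$ is grounded, and their union $M_\infty$ is $\omega$-free \cite[11.7.15]{ADH}. The same holds for elements $y_k^*\in L^*$ obtained in this way from $iy$.

If $\cR=\cR_0$, then $y_{k+1}$ and $y_{k+1}^*$ realize corresponding cuts, namely the cut just above the valuation ring. So $i$ extends to $M_\infty$ with $y_k\mapsto y_k^*$. Otherwise $\cR$ defines $\log$ by \cite{Mi}, so $M_\infty\subseteq M$ and $iy_k=y_k^*$. Then $M$ is $\omega$-free by Lemma~\ref{lem:adm}(ii) and Corollary~\ref{cor:omega}, which also show that $(y_k)$ and $(y_k^*)$ are coinitial in $M^{>\O}$ and $(iM)^{>\O}$. In both cases the embedding preserves the valuation ring.
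\end{proof}

\subsection*{Extending embeddings}

\begin{theorem}\label{thm:embed}
Let $L$, $L^*$ be $T$-closed, with $L^*$ $|L|^+$-saturated. Then every embedding into $L^*$ of an $\omega$-free pre-$H_T$-subfield of $L$ extends to $L$.
\end{theorem}
\begin{proof}
By Zorn, extend the embedding to a maximal $\omega$-free pre-$H_T$-subfield $K$ of $L$, and identify $K$ with its image. Maximality has the following consequence:
\begin{itemize}
\item[($*$)] \emph{If tuples $u$ in $L$ and $u^*$ in $L^*$ have the same type over $K$, and $u'=\Phi(u)$, $(u^*)'=\Phi(u^*)$ with $\Phi$ definable over $K$, then $u$ lies in $K$.}
\end{itemize}
Indeed, $K\<u\>\to K\<u^*\>$ is an isomorphism of $T$-differential fields. By Corollary~\ref{cor:omega}, both fields are $\omega$-free with valuation ring $\{f:|f|<K^{>\O}\}$.

We first show that $K$ is $T$-closed with $C=C_L$. Let $y\in L$ be such that $y'$ is algebraic over $K(y)$. By (F3), some $y^*\in L^*$ has the same type over $K$ in the language of ordered valued differential fields. It realizes the same cut, so $y\in K$ by ($*$). Hence $C=C_L$, and $K$ is a Liouville closed $H$-field. By Proposition~\ref{prop:fill} and ($*$), $K$ has no $T$-holes.

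Suppose $K[\imag]$ is not $1$-linearly newtonian. With $\hat K$ as in (F2), there is then $z$ as in Lemma~\ref{lem:planar}. Embedding $\hat K$ over $K$ into $L$ and into $L^*$ contradicts ($*$). So $K[\imag]$ is $1$-linearly newtonian, and thus $K$ is newtonian by (F5). Hence $K$ is $T$-closed by Proposition~\ref{prop:newton}.

Suppose $K\neq L$. We distinguish two cases.

\medskip\noindent
(1) \emph{$\Gamma^<$ is cofinal in $\Gamma_L^<$.} Take $y\in L\setminus K$, and $y^*\in L^*$ realizing the same cut. By Theorem~\ref{thm:max}, all $j_ny$ are independent. Suppose $j_{n+1}y$ and $j_{n+1}y^*$ have different types, with $n$ least. Then Lemma~\ref{lem:convex} gives a pre-$H_T$-field $M$ of rank $n\ge1$ over $K$. As an ordered valued field, $M$ is isomorphic to $K\<j_ny\>$, so it is an $H$-field with constant field $C$. This contradicts Theorem~\ref{thm:max}.

So $y\mapsto y^*$ defines an embedding of the $T$-differential field $K\<y,y',\dots\>$. It preserves the valuation ring, since each positive element of $L$ is bounded by a constant or exceeds an element of $K^{>\O}$. Its domain is $\omega$-free, because $L$ is $\omega$-free and $\Gamma^<$ is cofinal in $\Gamma_L^<$. This contradicts maximality.

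\medskip\noindent
(2) \emph{$\Gamma^<$ is not cofinal in $\Gamma_L^<$.} Take positive infinite $y\in L$ and $y^*\in L^*$ below $K^{>\O}$. Proposition~\ref{prop:trans} applies to $\lambda:=-y^{\dagger\dagger}$. So $y$ has infinite order, and $K_1:=K\<\lambda,\lambda',\dots\>_0$ is immediate over $K$. We have $\Psi<v(y^\dagger)<(\Gamma^>)'$. By asymptotic integration, no element of $\Gamma$ differs from $v(y^\dagger)$ by less than all of $\Gamma^>$. So by (V1), $\Gamma^>$ is coinitial in the positive part of the value group of $K_1\<y^\dagger\>_0$. By (V1) again, the roots of $y$ are coinitial in $M_0^{>\O}$, where $M_0:=K_1\<y^\dagger,y\>_0=K\<y,y',\dots\>_0$. The same holds for $y^*$.

Suppose $j_{n+1}y$ and $j_{n+1}y^*$ have different types, with $n$ least, and take $M$ from Lemma~\ref{lem:convex}. For all $b\in K^{>\O}$, both $y'$ and $(y^*)'$ lie strictly between $-(1/b)'$ and $b'$. Hence so does $z_0'\in M$. By Corollary~\ref{cor:omega}, $M$ has asymptotic integration and $\Gamma^<$ is cofinal in $\Gamma_M^<$. Writing $z_0'\asymp f'$ with $f\not\asymp1$, we get $b$ with $z_0'\succ b'$ or $z_0'\prec(1/b)'$, a contradiction.

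So $y\mapsto y^*$ defines an embedding of $T$-differential fields, and Lemma~\ref{lem:logs} contradicts maximality.
\end{proof}

\begin{cor}\label{cor:complete}
Every embedding between $T$-closed fields is elementary. Two $T$-closed fields are elementarily equivalent over any common $\omega$-free pre-$H_T$-subfield. Any two $T$-closed fields with small derivation are elementarily equivalent.
\end{cor}
\begin{proof}
Being $T$-closed is a first-order property. So the first claim follows from Theorem~\ref{thm:embed} by Robinson's test, and the second follows from the first and the same theorem. For the third, take an element $x$ with $x'=1$ in each field. It is positive infinite, so it generates isomorphic $T$-differential fields $\R\<x\>$. As $\cR_0$ is polynomially bounded, Lemma~\ref{lem:logs} applies to $M_0=\R\<x\>_0$. This reduces the third claim to the second.
\end{proof}

\section{The Intermediate Value Property}\label{sec:ivp}

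\noindent
Say that a pre-$H_T$-field $K$ has \emph{IVP} if for all $f<g$ in $K$ and all continuous definable $F\colon[f,g]\times K^r\to K$ with $F(j_{r+1}f)<0<F(j_{r+1}g)$, there is $y\in(f,g)$ with $F(j_{r+1}y)=0$. This property is invariant under compositional conjugation.

\begin{prop}\label{prop:ivp}
Every Liouville closed $\omega$-free $H_T$-field $K$ has a $T$-closed extension with IVP whose elements have finite order over $K$.
\end{prop}
\begin{proof}
We arrange that $K$ has small derivation. Let $\mathcal C$ be the class of pre-$H_T$-field extensions of $K$ whose elements have finite order over $K$. A chain construction gives $M\in\mathcal C$ with the following property: each system
\[ j_ny\in U,\qquad y^{(n)}=G(j_ny) \]
definable over $M$ that is solvable in an extension of $M$ in $\mathcal C$ is solvable in $M$. By Corollary~\ref{cor:omega}, $M$ is $\omega$-free.

Moreover, $K$ is cofinal in $M$. For if $y>K$, then $y^\dagger>K^\dagger=K$, and $y^\dagger\prec y^{1/k}$ for all $k\ge1$. So $vy,v(y^\dagger),v(y^{\dagger\dagger}),\dots$ lie in distinct new archimedean classes, contradicting Lemma~\ref{lem:adm} and (V1). In particular, $\varepsilon^\dagger\to-\infty$ as $\varepsilon\to0$ in $M^>$.

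\medskip\noindent
\textbf{Claim:} \emph{$M$ has IVP.}

\smallskip\noindent
Suppose $f,g,F$ are a counterexample. As the derivation is continuous,
\[ Y\ :=\ \{y\in[f,g]:F(j_{r+1}y)>0\}\cup(g,+\infty) \]
is a nonempty proper clopen subset of $M$. Let $n$ be least such that $Y=\{y:j_{n+1}y\in X\}$ for some definable $X\subseteq M^{n+1}$. Then $n\ge1$, by o-minimality. By minimality of $n$ and compactness, an elementary extension of $M$ has elements $y_1,y_2$ such that $j_ny_1$ and $j_ny_2$ have the same type over $M$, while exactly one of $j_{n+1}y_1$, $j_{n+1}y_2$ lies in $X$. The tuples $j_ny_i$ are independent over $M$. Otherwise both $y_i$ would satisfy the same definable equation of minimal order $<n$, and differentiating it would show that the $j_{n+1}y_i$ have the same type.

Take a $C^1$-cell decomposition that partitions $X$, and let $U\subseteq M^n$ be the open cell containing the $j_ny_i$. Among the functions of the decomposition over $U$ there is a $G$ with two properties: its graph lies weakly between $j_{n+1}y_1$ and $j_{n+1}y_2$, and this graph and its two adjacent bands are neither all inside nor all outside $X$. By Lemma~\ref{lem:convex} and the choice of $M$, some $y\in M$ satisfies $j_ny\in U$ and $y^{(n)}=G(j_ny)$.

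For small $\varepsilon>0$ we have $\varepsilon^{(k)}\sim\varepsilon(\varepsilon^\dagger)^k$ for $k\le n$, and these tend to $0$ with $\varepsilon$. As $G$ is Lipschitz near $j_ny$ and $\varepsilon^\dagger\to-\infty$, we get
\[ (y\pm\varepsilon)^{(n)}-G\big(j_n(y\pm\varepsilon)\big)\ \sim\ \pm\varepsilon^{(n)}. \]
So the points $j_{n+1}(y\pm\varepsilon)$ lie in the two adjacent bands. But $Y$ is clopen, so $y$ and $y\pm\varepsilon$ are all inside or all outside $Y$. This contradiction proves the claim.

\medskip
We use IVP three times to see that $M$ is a Liouville closed $H$-field. Given $u\preceq1$, asymptotic integration gives $\varepsilon\prec1$ with $|u'|<\varepsilon'$. So $y'=u'$ has a solution between $\pm\varepsilon$, and $u$ is infinitely close to a constant. Given $b\in M$, take $f,g\in K^{>\O}$ with $f',g^\dagger>|b|$. Then $y'=b$ has a solution in $(-f,f)$, and $y'=by$ has one in $(1/g,g)$. By (F7), $M$ is closed.

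Finally, let $\fv$, $G$ be as in (N), and define $F$ and $A$ as in Section~\ref{sec:holes}. Take $h=\fv^q$ with $3<q<4$ and $vh\notin\exc(A)$. Then $A(h)\succ\fv^5$ by Lemma~\ref{lem:linear}, while $F(\pm h)\mp A(h)\prec\fv^5$ by \eqref{eq:der} and Taylor's formula. So $F(h)$ and $F(-h)$ have opposite signs. Extend $G$ continuously to $M^n$; then IVP gives a zero of $F$ in $(-h,h)$. Thus $M$ is $T$-closed.
\end{proof}

\begin{cor}\label{cor:ivp}
Every $T$-closed field has IVP.
\end{cor}
\begin{proof}
The extension in Proposition~\ref{prop:ivp} is elementary, by Corollary~\ref{cor:complete}.
\end{proof}

\section{The Main Theorems}\label{sec:main}

\noindent
Theorem~A is contained in Theorem~\ref{thm:hardy}. That theorem and Corollary~\ref{cor:ivp} give Theorem~B. Together with Corollary~\ref{cor:complete} it also gives Theorem~C, once we know the following.

\begin{prop}\label{prop:T}
For $\cR=\R_{\an}$ and for $\cR=\R_{\anexp}$, the $H_T$-field $\T$ is $T$-closed.
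\end{prop}
\begin{proof}
The $H$-field $\T$ is closed, so by Proposition~\ref{prop:newton} it suffices to exclude $T$-holes. Let first $\cR=\R_{\an}$. Suppose we have a $T$-hole in normal form, and work in the corresponding conjugate $\T^\phi$.

For a nonzero operator $B$, write $v_B(vh)$ for the valuation of the operator $Bh$. These functions are strictly increasing and compose under products of operators, and $v_B(\alpha)-v_B(\beta)=\alpha-\beta+o(\alpha-\beta)$ \cite[5.6, 6.1]{ADH}. If $B=\der-g$, then $v(B(h))=v_B(vh)$ unless $h^\dagger-g\prec1$. That exception confines $vh$ to a single coset of $\Gamma^\flat=\{\gamma:\psi(\gamma)>0\}$. As $A$ splits over $\T[\imag]$, it follows that $v(A(h))=v_A(vh)$ for all $vh$ outside at most $n$ cosets of $\Gamma^\flat$. Since $v\fv\in\Delta\setminus\Gamma^\flat$, no such coset is cofinal in $\Delta$. So there is $\fm\preceq\fv^{n+3}$ in $\fM$ such that
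\[ v\fm\le vh\in\Delta\quad\Longrightarrow\quad vh\notin\exc(A)\ \text{ and }\ v(A(h))=v_A(vh). \]

By its construction \cite[Appendix~A]{ADH}, $\T$ is a directed union of differential subfields that are Hahn fields over $\R$ with divisible value group. These are $\cL$-substructures \cite{DMM}. Take such a subfield $K$ that contains $\phi$, the parameters of $G$, and an element within $\fm$ of $y$. By the Equalizer Theorem \cite[6.0.1]{ADH}, $v_A$ maps $\Gamma_K$ onto $\Gamma_K$.

As $K$ is spherically complete, some $b\in K$ makes $\gamma:=v(y-b)$ maximal. Then $v\fm\le\gamma\in\Delta$ and $\gamma\notin\Gamma_K$, so $v_A(\gamma)\notin\Gamma_K$. Take $a\in\T$ so close to $y$ that $v(a-b)=\gamma<v(F(a))$. By \eqref{eq:diff} and Lemma~\ref{lem:linear}, $F(a)-F(b)\sim A(a-b)$, which has valuation $v_A(\gamma)\le\gamma$. Hence $v(F(b))=v_A(\gamma)$. This contradicts $F(b)\in K$.

Now let $\cR=\R_{\anexp}$ and $\cR_0=\R_{\an}$. Given a $T$-hole in $\T$, Propositions~\ref{prop:ivp} and~\ref{prop:fill} yield a special element of finite order over $\T$. By Lemma~\ref{lem:adm} it has finite $T_0$-order. So it gives a $T_0$-hole, which we have just excluded.
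\end{proof}

\begin{cor}\label{cor:maxhardy}
If $\cR$ is polynomially bounded, then every maximal $\cR$-Hardy field $H$ is a maximal Hardy field.
\end{cor}
\begin{proof}
Suppose $E\neq H$ is a maximal Hardy field containing $H$. By Lemma~\ref{lem:germs} and compactness, it suffices to find $y\in E\setminus H$ such that for each $n$ the semialgebraic type of $j_ny$ over $H$ implies a complete type. By (F3) we may view $E$ as an $H$-subfield of an elementary extension of the $H_T$-field $H$.

Suppose some $y\in E$ is weakly immediate over $H$. If $y$ is not almost special, use (F1), (F4), and Proposition~\ref{prop:trans}. Otherwise, arrange that $y\prec1$ is special. As $H$ has no $T$-holes, no thin set is adherent, so for each $n$ the cubes determine a complete type.

If there is no such element, take $f_k$, $g_k$ from Lemma~\ref{lem:nested}, and put $y:=f_0$ and $u_k:=f_k/g_k$. The tuples $j_ny$ and $(u_0,\dots,u_{n-1})$ generate the same field over $H$. Realize the semialgebraic type of $(u_k)$ in any model of $T$ extending $H$, valued by the convex hull of $\R$. By (V1), $H\<u_0,\dots,u_{k-1}\>$ has value group $\Gamma\oplus\bigoplus_{i<k}\Lambda\,vu_i$. So the cut of $u_k$ over this field is determined by the signs of $u_k$ and $vu_k$ and by the ordering of the archimedean classes involved. These data depend only on the semialgebraic type.
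\end{proof}

\end{document}
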